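\documentclass{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}[theorem]
\newenvironment{proofclaim}{\noindent\textbf{Proof of Claim:}}{\hfill$\square$\par\medskip}
\newcommand{\dic}{\overrightarrow{\chi}}
\newcommand{\diomega}{\overrightarrow{\omega}}
\newcommand{\mF}{\mathcal F}
\newcommand{\mC}{\mathcal C}
\newcommand{\mY}{\mathcal Y}

\title{The Gy\'arf\'as--Sumner problem for ordered graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An ordered graph $F$ is \emph{$\chi$-binding} if the chromatic number of ordered graphs with no induced copy of $F$ is bounded by a function of their clique number. We determine all $\chi$-binding ordered graphs. They are built, by inserting graphs into one another, from the star forests that satisfy two simple conditions on the ordering. A special case is that every ordered matching is $\chi$-binding, which was announced by Bria\'nski, Davies and Walczak. We deduce that a tournament is $\dic$-binding as soon as one of its backedge graphs lies in our class, and that this remains true after inserting arbitrary $\dic$-binding tournaments.
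\end{abstract}

\tableofcontents

\section{Introduction}

All our graphs are simple and, apart from one ultraproduct, finite. An \emph{ordered graph} is a graph with a total ordering $<$ of its vertices. A \emph{copy} of $F$ in $G$ is an induced subgraph of $G$ that is isomorphic to $F$ as an ordered graph. We call $F$ \emph{$\chi$-binding} if there is a function $f$ such that $\chi(G)\le f(\omega(G))$ for every ordered graph $G$ with no copy of $F$. For unordered graphs, the Gy\'arf\'as--Sumner Conjecture asserts that the corresponding property characterises forests.

Ordered graphs underlie the clique number of tournaments. Given a tournament $T$ and an ordering $\prec$ of its vertices, the \emph{backedge graph} $T^\prec$ is the ordered graph formed by the arcs that point from right to left. Minimising $\chi(T^\prec)$ and $\omega(T^\prec)$ over all orderings gives the dichromatic number $\dic(T)$ and the clique number $\diomega(T)$. Aboulker, Aubian, Charbit and Lopes~\cite{AACL} call a tournament $H$ \emph{$\dic$-binding} if $\dic$ is bounded by a function of $\diomega$ on $H$-free tournaments, and they ask which tournaments have this property. Their conjecture that a backedge forest suffices was refuted by Aubian~\cite{Aub,AC}. They also noted that a $\chi$-binding backedge graph does suffice. This leads to a question studied by Bria\'nski, Davies and Walczak~\cite{BDW}: \emph{which ordered graphs are $\chi$-binding?}

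Ordered stars are $\chi$-binding by a theorem of Chudnovsky, Scott and Seymour~\cite{CSS19}. Bria\'nski, Davies and Walczak announced in 2022 that ordered matchings are $\chi$-binding. We know of no written proof. The statement is recorded as a conjecture in~\cite{AACL}, and Aubian and Coulomb~\cite{AC} use it to show that tournaments of bounded twin-width are $\dic$-bounded (see~\cite{TZ} for another proof). The case of two crossing edges already contains the theorem of Rok and Walczak~\cite{RW} that outerstring graphs are $\chi$-bounded. On the other hand, many ordered forests are not $\chi$-binding~\cite{ARU,KT,Tom}. For the non-induced problem, see~\cite{ARU,BCTT}.

We answer the question completely. An edge $xy$ \emph{passes over} $v$ if $x<v<y$, and a vertex is \emph{two-sided} if it has both a left and a right neighbour. An ordered graph is \emph{basic} if it is a forest of stars such that:
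\begin{enumerate}[(B1)]
\item no edge passes over a two-sided vertex;
\item if a vertex has at least two left neighbours, they are the first vertices of the graph, and if it has at least two right neighbours, they are the last vertices of the graph.
\end{enumerate}
An ordered graph on $n$ vertices has $n+1$ \emph{gaps}, the two outer ones included. A gap is \emph{open} unless it lies between two left neighbours, or between two right neighbours, of one vertex. To \emph{insert} $F'$ in a gap of $F$ is to place $F'$ there, with no edge between $F$ and $F'$. Let $\mF$ be the smallest class that contains the basic graphs and is closed under insertion in open gaps.

\begin{theorem}\label{thm:main}
An ordered graph is $\chi$-binding if and only if it belongs to $\mF$.
\end{theorem}

For example, on vertices $1<2<\cdots$, the edge sets $\{13,24,25\}$ and $\{12,24,35,56\}$ are $\chi$-binding, while $\{13,14,25\}$ and $\{13,24,35\}$ are not. Matchings are basic, so the results of~\cite{AACL} that were conditional on the matching statement now hold outright. For tournaments we get more.

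\begin{corollary}\label{cor:tour}
Suppose that a backedge graph of a tournament $H$ is obtained from a member of $\mF$ by inserting, in zero or more distinct open gaps, backedge graphs of $\dic$-binding tournaments. Then $H$ is $\dic$-binding.
\end{corollary}

Section~\ref{sec:def} fixes notation. Section~\ref{sec:neg} proves the ``only if'' part of Theorem~\ref{thm:main} by means of four constructions. Section~\ref{sec:large} reduces the ``if'' part and the corollary to finding certain chains of matchings. The search for a chain depends on whether a set of large chromatic number can be dominated from one side. Section~\ref{sec:covers} treats the case where it can, and Section~\ref{sec:nocovers} the case where it cannot. We close with two questions.

Several ideas come from earlier work. Three of the constructions are ordered versions of known ones, credited below. We recall that Bria\'nski, Davies and Walczak also reported that stars are the only connected examples, so we claim no novelty for the exclusion of four-vertex paths. Lemma~\ref{lem:delay} is a variant of the delayed decompositions of~\cite{BT,BCTT}. The use of a largest clique attached to a set, and the dichotomy that follows it in Section~\ref{sec:nocovers}, are modelled on the two types of cables in~\cite{CSS17}.

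\section{Definitions and Notations}\label{sec:def}

For sets of vertices, $A<B$ means that every vertex of $A$ is to the left of every vertex of $B$. The set $A$ is \emph{complete} to $B$ if all edges between them are present, and \emph{anticomplete} if none is. The \emph{mirror} of an ordered graph is obtained by reversing its ordering. A path is \emph{monotone} if it visits its vertices from left to right. A single vertex counts as a star.

An interval of $F$ is \emph{closed} if no edge joins it to its complement, and $F$ is \emph{indecomposable} if it has no closed interval other than $\emptyset$ and $V(F)$. Suppose that the left neighbours of each vertex of $F$ form an interval, and so do its right neighbours, as is the case in basic graphs. If $J$ is a closed interval, then $F$ arises by inserting $F[J]$ in an open gap of $F-J$.

Besides Ramsey's Theorem, we use the following results.

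\begin{theorem}[\cite{Erd}]\label{thm:girth}
There are graphs of arbitrarily large girth and chromatic number.
\end{theorem}

\begin{theorem}[\cite{CSS19}]\label{thm:star}
For every oriented star $S$ and every $k$, oriented graphs with no induced subdigraph isomorphic to $S$, and whose underlying graph has clique number at most $k$, have bounded (undirected) chromatic number.
\end{theorem}

\begin{theorem}[\cite{NSS}]\label{thm:nss}
Every tournament $T$ and ordering $\prec$ satisfy $\chi(T^\prec)/\omega(T^\prec)\le\dic(T)\le\chi(T^\prec)$.
\end{theorem}

\begin{theorem}[Borsuk graphs, see \cite{Mat}]\label{thm:borsuk}
For every $n$ and $\varepsilon>0$, there is a finite graph of chromatic number $n+2$ whose vertices are unit vectors of $\mathbb R^{n+1}$ and whose edges $uv$ satisfy $\|u+v\|\le\varepsilon$.
\end{theorem}

\section{Ordered graphs that are not $\chi$-binding}\label{sec:neg}

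\subsection{Four constructions}

\begin{lemma}\label{lem:four}
For each of the following properties, there are triangle-free ordered graphs of arbitrarily large chromatic number that have it.
\begin{enumerate}[(a)]
\item The right neighbours of each vertex form an interval. Two vertices with a common right neighbour have the same right neighbours.
\item There is no induced monotone path on four vertices. Each vertex $y$ is the first vertex of an interval $D(y)$ that contains the right neighbours of its members. Every vertex of $D(y)\setminus\{y\}$ with a neighbour to the left of $y$ is adjacent to $y$ or to all left neighbours of $y$.
\item For each vertex $w$ there is an interval $J(w)<w$ that contains the left neighbours of $w$. Every vertex of $J(w)$ not adjacent to $w$ has all its neighbours in $J(w)$. If $w'<w$ have a common left neighbour, then $w'\in J(w)$.
\item If $w'<w$ have a common left neighbour, then every right neighbour of $w$ is adjacent to $w'$.
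\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take the shift graphs of Erd\H{o}s and Hajnal. The vertices are the pairs $(i,j)$ with $1\le i<j\le n$, in lexicographic order, and $(i,j)$ is adjacent to $(j,\ell)$. These graphs are triangle-free, with chromatic number at least $\log_2 n$.

\medskip
(b) We take the game graph, in the sense of~\cite{KW}, of an on-line colouring strategy of the kind used in~\cite{GL}. A \emph{position} is a sequence of vertices cut into consecutive \emph{groups}, each split into two possibly empty \emph{sides}. A \emph{move} picks $r\ge0$ and one side in each of the last $r$ groups, and appends a new vertex adjacent exactly to these sides. The $r$ groups and the new vertex then become one group, one of whose sides is the union of the picked sides. Thus every edge joins the two sides of a group.

The vertices of our graph are the non-empty sequences of at most $n$ moves from the empty position. A sequence stands for the vertex created by its last move, and is adjacent to those of its prefixes that stand for the neighbours given by this move. Order the sequences lexicographically, with prefixes first, and let $D(y)$ consist of $y$ and its extensions.

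A triangle or a monotone path lies in a single position. So there is no triangle. In a monotone path $abcd$, the vertices $a$ and $c$ are on the same side, so $d$ is adjacent to $a$. If $y'\in D(y)\setminus\{y\}$ has a neighbour to the left of $y$, then its move picks a side of the group of $y$. This gives (b).

Fix a proper colouring. We show that, within $2^c-1$ moves and without touching the existing groups, one can create a group with a side that carries at least $c$ colours. For $c=1$ this is clear. For the inductive step, create two groups with such sides $A$ and $B$. If $A\cup B$ carries more than $c$ colours, pick $A$ and $B$. Otherwise $A$ and $B$ carry the same colours. Then pick $A$ and the side opposite to $B$, so that the new vertex joins $B$ and has a new colour.

\medskip
(c) We order the graphs of Burling~\cite{Bur}, described as in~\cite{PT}. We define rooted trees $T_c$ in which the children of each node are ordered and each node $v$ has a possibly empty downward path $P(v)$. The graph joins $v$ to all nodes of $P(v)$. The tree $T_1$ is one node. To get $T_{c+1}$, take $T_c$, and for each leaf $t$ take a new copy $T'$ of $T_c$. Give $t$ a child $v_P$ with $P(v_P)=P$ for each root-to-leaf path $P$ of $T'$, and give it the root of $T'$ as its last child.

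No edge joins a node to a descendant, so each $P(v)$ is stable. In every proper colouring, some root-to-leaf path of $T_c$ carries at least $c$ colours. Indeed, in $T_{c+1}$, take such a path $B$ in the top copy and such a path $P$ in the copy below it. Either $P$ has a colour missing from $B$, or $B$ has more than $c$ colours, or $v_P$ has a colour missing from $B$.

For each node $w$, define a list $J(w)$. It consists of the lists of the children of $w$, in order, followed by the nodes whose path ends at $w$ and the children of $w$ whose path is empty. Order the graph by the list of the root, followed by the root. A non-empty $P(v)$ starts at the last sibling of $v$. Hence $J(w)$ is an interval to the left of $w$, and it consists of the proper descendants of $w$ and the nodes $v$ with $w\in P(v)$. So the right neighbours of $v$ are the nodes of $P(v)$, and the graph is triangle-free. A proper descendant $v$ of $w$ has all its neighbours in $J(v)\cup P(v)\subseteq J(w)$. Finally, of two nodes of $P(v)$, the earlier one is a descendant of the later one.

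\medskip
(d) Let $h=n+2$ and $C=1+h2^{n+1}(3\sqrt{n+1}+2)$. Set $r_j=C^{j-1}\varepsilon$, with $\varepsilon$ so small that $r_h<2/3$. Take the graph of Theorem~\ref{thm:borsuk}, with colour classes $V_1<\dots<V_h$. To order $V_j$, tile $\mathbb R^{n+1}$ by cubes of side $3r_j$, label each cube by the parities of its coordinates, and sort the points of $V_j$ by label.

Call two vertices \emph{siblings} if they have a common left neighbour. For $j=2,\dots,h$ in turn, add edges so that the set of left neighbours of each $v\in V_j$ becomes closed under passing to an earlier sibling. The resulting graph satisfies (d).

We check by induction that $\|u+v\|\le r_j$ for every edge $uv$ with $u<v\in V_j$. Siblings in $V_1\cup\dots\cup V_i$ are at distance at most $2r_i$. So two siblings in $V_i$ with the same label lie in the same cube. A decreasing sequence of siblings in $V_1\cup\dots\cup V_{j-1}$ therefore visits at most $h2^{n+1}$ cubes, one after the other, and its ends are at distance at most $(C-1)r_{j-1}$. This proves the bound. A triangle $uvw$ would give $2=\|(u+v)-(v+w)+(w+u)\|\le3r_h<2$.
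\end{proof}

\subsection{The ``only if'' part}

\begin{proposition}\label{prop:onlyif}
Every $\chi$-binding ordered graph belongs to $\mF$.
\end{proposition}

\begin{proof}
Let $F$ be $\chi$-binding. Then $F$ and its mirror have copies in each of the four families of Lemma~\ref{lem:four}. By Theorem~\ref{thm:girth}, $F$ is a forest. By (a), the left neighbours and the right neighbours of each vertex form intervals.

Suppose that $F$ has an induced path on four vertices. By (b), its two inner vertices are not both two-sided in the path. By (a), one of them is. So, up to mirroring, the path is $w''uww'$ with $u<w''$ and $u<w<w'$. By (d) we have $w<w''$. Then (c) gives $w<w'<w''$, and so $w'$ is adjacent to $u$ by (a), a contradiction. Hence $F$ is a forest of stars.

Induced subgraphs of $F$ are $\chi$-binding. By induction we may therefore assume that $F$ is indecomposable, and we show that it is basic.

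Let $y$ be two-sided, and let $D$ be the interval of $F$ starting at $y$ given by (b). As $y$ is the centre of its star, no vertex of $D\setminus\{y\}$ has a neighbour to the left of $y$. So $D\setminus\{y\}$ has all its neighbours in $D$. The mirror argument gives a similar interval $D'$ ending at $y$. Then $D'\cup D$ is closed, so it is $V(F)$, and (B1) holds.

Let $u$ have at least two right neighbours, the last one being $w$. These neighbours are consecutive leaves. By (c), there is an interval that ends at $w$ and contains $u$, and that no edge leaves except possibly edges from $u$ to the left. If $u$ has no left neighbour, this interval is closed. Otherwise no edge passes over $u$, and the set of all vertices up to $w$ is closed. In both cases $w$ is the last vertex. Together with its mirror, this is (B2).
\end{proof}

\section{Large sets and chains}\label{sec:large}

\subsection{First properties of large sets}

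From now on we fix integers $k$ and $\tau$, and ordered graphs $G_1,G_2,\dots$ of clique number at most $k$. We assume that all their induced subgraphs of clique number less than $k$ are $\tau$-colourable. To avoid tracking constants, we work in their ultraproduct $G$ along a non-principal ultrafilter.

Sets of vertices, maps and auxiliary graphs are always \emph{internal}, that is, given by a sequence of such objects in the graphs $G_n$. We may thus take first or last vertices, choose extremal objects and run greedy procedures as in a finite graph. A set is \emph{small} if, for some integer $c$, it is $c$-colourable for almost all $n$. It is \emph{large} otherwise. To \emph{shrink} a large set is to replace it by a large subset. We use the following facts freely.

\begin{itemize}
\item A finite union of small sets is small. So a large set can be shrunk to make any finitely-valued map constant, or to span no edge of an auxiliary graph of bounded chromatic number.
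\item The neighbourhood of a vertex is small, and every large set contains a clique of size $k$.
\item A large set can be cut into any finite number of consecutive large parts.
\item If all members of an internal family of sets are small, then one bound $c$ works for all of them (consider a member of largest chromatic number).
\end{itemize}

A family of objects, not necessarily internal, is \emph{available} in a large set $Z$ if every large subset of $Z$ contains one of them. If a family is not available, we can shrink $Z$ so that it contains no member. Hence, if a finite union of families is available, then after shrinking $Z$ one of them is available.

\begin{lemma}\label{lem:prep}
Let $d$ be an integer. Every large set $Z$ has a large subset $Z'$ such that, for every edge $xy$ of $Z'$ with $x<y$:
\begin{enumerate}[(i)]
\item the vertices of $Z$ between $x$ and $y$ form a large set;
\item $y$ has a stable set of $d$ neighbours in $Z$ to the left of $x$;
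\item $y$ has a stable set of $d$ right neighbours in $Z$, none of them adjacent to $x$;
\end{enumerate}
and the mirror statements of (ii) and (iii) hold as well.
\end{lemma}

\begin{proof}
Each property passes to subsets of $Z'$, so we treat them separately. For (i), let $c=\lfloor\sqrt{\chi(Z)}\rfloor$. Cut $Z$ greedily into intervals of chromatic number $c$ (at most $c$ for the last one), and colour each of them with $c$ colours. Classify the vertices by their colour and by the parity of their interval. One of these $2c$ classes is large, and each of its edges spans a whole interval.

Let $R$ be such that any $R$ vertices include a stable set of size $d$. For (ii), the edges joining each vertex to its first $R$ left neighbours in $Z$ form a graph of bounded chromatic number.

For (iii), call an edge $xy$ with $x<y$ \emph{bad} if fewer than $R$ right neighbours of $y$ in $Z$ are non-adjacent to $x$. Let $Z_0=Z$, and let $Z_{s+1}$ consist of the vertices of $Z_s$ with more than $kR$ bad edges going right to $Z_s$. If $Z_k$ is empty, the bad edges form a graph of bounded chromatic number, and we are done. Otherwise we build a monotone path $v_0\dots v_k$ of bad edges, with $v_s\in Z_{k-s}$, whose vertices are pairwise adjacent, which is impossible. Given $v_0,\dots,v_s$, consider a right neighbour of $v_s$ that misses some $v_i$, with $i$ maximum. It is a right neighbour of $v_{i+1}$ that misses $v_i$. So there are at most $sR$ such vertices, and $v_{s+1}$ can be chosen.
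\end{proof}

\subsection{Reduction to chains}

A \emph{block} is an ordered perfect matching whose first and last vertices are non-adjacent. A \emph{chain} is obtained from blocks $M_1,\dots,M_r$, with $r\ge1$, by identifying the last vertex of each block with the first vertex of the next. To \emph{thicken} an end of a chain is to replace its extreme vertex by $d$ consecutive non-adjacent twins. To \emph{fringe} it is to add $d$ new vertices beyond the extreme vertex, adjacent only to it. A \emph{$d$-chain} is a chain in which each of the two ends has been thickened or fringed. Note that $d$-chains are basic, and that their mirrors are $d$-chains. Sections~\ref{sec:covers} and~\ref{sec:nocovers} prove the following.

\begin{proposition}\label{prop:chain}
Every large set contains a copy of every $d$-chain.
\end{proposition}

A copy of $F$ in $Z$ is \emph{roomy} if each of its open gaps contains a large subset of $Z$. The two outer gaps cause no trouble, as we can cut $Z$ into three large parts and work in the middle one. We make three observations.

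\begin{enumerate}[(R1)]
\item If every large set contains roomy copies of $F$ and $F'$, the same holds for the graph obtained by inserting $F'$ in an open gap of $F$. Indeed, find $F$, delete the neighbours of its vertices from the gap, and find $F'$ in what remains.
\item Every large set contains a roomy copy of every ordered star. This follows from Lemma~\ref{lem:prep}(i) and Theorem~\ref{thm:star}, with edges oriented from left to right.
\item Let $F$ be basic and indecomposable, and not a star. Its two-sided vertices cut it into parts, which share their extreme vertices. If the first and last vertices of a part are adjacent, then the part is a star, since its other vertices would form a closed interval. Such a part is a fringe, at one end of $F$. All other parts are blocks, possibly thickened at an end of $F$. In particular, the component of the first vertex of $F$ is either a star with only left leaves, or a star whose left leaves are immediately followed by its centre and which has exactly one right leaf.
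\end{enumerate}

\begin{theorem}\label{thm:roomy}
Every large set contains a roomy copy of every member of $\mF$.
\end{theorem}

\begin{proof}
By (R1) and (R2), it suffices to consider $F$ as in (R3). Insert a new edge in each open gap of $F$ that lies between two consecutive non-adjacent vertices. By (R3), the result is an induced subgraph of a $d$-chain. Find it in the set $Z'$ of Lemma~\ref{lem:prep}. Each inner open gap of $F$ then contains the span of an edge of $Z'$, and hence a large set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:tour}]
Suppose that $F\in\mF$ is not $\chi$-binding. Let $k$ be minimum such that ordered graphs with clique number at most $k$ and no copy of $F$ have unbounded chromatic number. Take such graphs $G_n$ with $\chi(G_n)\ge n$. They satisfy our standing assumption and $V(G)$ is large. So almost all $G_n$ contain $F$, a contradiction. With Proposition~\ref{prop:onlyif}, this proves the theorem.

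For the corollary, argue in the same way with the backedge graphs of $H$-free tournaments, and find a roomy copy of the given member of $\mF$. Treat the gaps in turn. In each, take a large set anticomplete to all vertices chosen so far. By Theorem~\ref{thm:nss}, it induces a tournament with clique number at most $k$ and unbounded dichromatic number, which therefore contains the required $\dic$-binding tournament. Together these vertices induce $H$.
\end{proof}

A \emph{cover} is a map $x$, defined on a large set $W$, such that $x(W)<W$ and each $z\in W$ is adjacent to $x(z)$. It \emph{lies in} a set if its domain and its image do. After shrinking and possibly mirroring the set given in Proposition~\ref{prop:chain}, either covers are available in it, or it contains neither a cover nor the mirror of a cover. These are the subjects of the next two sections. In both, $F$ is a fixed $d$-chain with blocks $M_1,\dots,M_r$.

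\section{Large sets with covers}\label{sec:covers}

\subsection{Good covers}

A \emph{$D$-fold cover} is a tuple $X$ of $D$ covers, its \emph{coordinates}, with a common domain $W$, such that each $X(z)$ is a stable set of $D$ vertices. A cover $y$ lying in $W$ is \emph{compatible} with $X$ if $z$ is anticomplete to $X(y(z))$ for all $z$ in the domain of $y$. We call $X$ \emph{good} if compatible covers are available in $W$. Goodness is preserved when we drop coordinates or shrink the domain.

\begin{lemma}\label{lem:good}
Let $\mY$ be a family of covers, closed under shrinking domains and available in $Z$. For every $D$, good $D$-fold covers with coordinates in $\mY$ are available in $Z$.
\end{lemma}

\begin{proof}
Take many members of $\mY$, each lying in the domain of the previous one, and apply Ramsey's Theorem. This shows that $D'$-fold covers with coordinates in $\mY$ are available for every $D'$.

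Suppose that a large set $W_0\subseteq Z$ contains no good $D$-fold one. For $i=1,\dots,k$, take a $kD$-fold cover $X_i$ lying in $W_{i-1}$, with domain $W_i$, and shrink $W_i$ in two ways. First, make sure that $W_i$ contains no cover compatible with some $D$ coordinates of $X_i$. Second, if $i>1$, delete every $z\in W_i$ that has a neighbour $y$ in the image of $X_i$ and is non-adjacent to at least $D$ vertices of $X_{i-1}(y)$. These vertices $z$ form a small set, by the first property of $W_{i-1}$.

Pick $y_{k+1}\in W_k$. For $i=k,\dots,1$, we pick $y_i\in X_i(y_{i+1})$ adjacent to all of $y_{i+1},\dots,y_{k+1}$. This is possible because each of $y_{i+2},\dots,y_{k+1}$ lies in $W_{i+1}$ and is adjacent to $y_{i+1}$, and so misses fewer than $D$ vertices of $X_i(y_{i+1})$. We get a clique of size $k+1$, a contradiction.
\end{proof}

\subsection{Embedding a block}

The next lemma embeds a block while leaving its last edge undecided.

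\begin{lemma}\label{lem:block}
Let covers be available in $Z$, let $M$ be a block with $m$ edges, and let $d\ge1$. Assume one of the following.
\begin{enumerate}[(1)]
\item $M^*$ is $M$ with its left end thickened.
\item $M^*$ is $M$ with its left end fringed, and $X$ is a good $(m(d-1)+1)$-fold cover with domain $Z$.
\end{enumerate}
Then there are a finite set $S$ and a good cover $x$ lying in $Z$, with domain $W$, such that for every $z\in W$ the set $S\cup\{x(z),z\}$ is a copy of $M^*$ with last vertex $z$. The set $S$ lies in $Z$, except that in case (2) the fringe lies in the image of $X$.
\end{lemma}

\begin{proof}
We first choose an available family $\mY$ of covers. In case (1), take all covers. In case (2), an \emph{apex} of a cover is a stable set of $d$ vertices in the image of $X$ that is complete to the image of the cover. If covers with an apex are available, let $\mY$ consist of the covers that have an apex anticomplete to their domain. Otherwise, shrink $Z$ so that no cover in it has an apex, and let $\mY$ consist of the covers compatible with $X$.

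In case (2), for $y\in\mY$ and $z$ in its domain, let $L(y,z)$ be the apex of $y$ or the set $X(y(z))$, respectively. It is stable, complete to $y(z)$ and anticomplete to $z$. In case (1), let $L(y,z)=\emptyset$.

Let $N$ be a large integer, let $E=\{(i,j,t)\in[N]^3:i<j\}$, and let $D=Nk^{|E|}$. Start from $Z_0=Z$. For $j=1,\dots,N$, cut $Z_{j-1}$ into two large parts and call the left one $S_j$. In the right one, take a good $D$-fold cover $Y_j$ with coordinates in $\mY$, and call its domain $Z_j$. For $e=(i,j,t)\in E$, set initially $W_e=S_j$ and $Y_e=Y_i$.

We process the elements of $E$ by increasing $t$. When we reach $e$, we freeze $W_e$ and $Y_e$ and choose a vertex $w_e$ as follows.

\begin{claim}
There is $w_e\in W_e$ such that, for every unprocessed $e'$, there is a large set of $z\in W_{e'}$ for which $w_e$ misses at least a fraction $1/k$ of $Y_{e'}(z)$.
\end{claim}
\begin{proofclaim}
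Otherwise every $w\in W_e$ fails for some $e'$. A large set of them, and so some clique $Q$ of size $k$, fails for the same $e'$. For all $z\in W_{e'}$ outside a small set, each vertex of $Q$ misses less than a fraction $1/k$ of $Y_{e'}(z)$. Then some vertex of $Y_{e'}(z)$ is complete to $Q$, which is impossible.
\end{proofclaim}

Let $B_e$ consist of $w_e$, of $Y_e(w_e)$, and of the sets $L(y,w_e)$ for the coordinates $y$ of $Y_e$. For each unprocessed $e'$, shrink $W_{e'}$ and keep at least a fraction $1/k$ of the coordinates of $Y_{e'}$, so that for each remaining coordinate $y$:
\begin{itemize}
\item $w_e$ is anticomplete to $y(W_{e'})$;
\item $B_e$ is disjoint from and anticomplete to $W_{e'}$;
\item each vertex of $B_e$ is complete or anticomplete to $y(W_{e'})$.
\end{itemize}
Every $Y_e$ keeps at least $N$ coordinates. For $p\le N$, let $v(e,p)$ be the $p$-th vertex of $Y_e(w_e)$.

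Consider two quadruples $(i,j,t,p)$ and $(i',j',t',p')$ with eight distinct entries, where $i<j$, $i'<j'$ and $\{i,j,i',j'\}<\{t,t'\}<\{p,p'\}$. By Ramsey's Theorem there is a set $H\subseteq[N]$, as large as we wish, in which the adjacency of $v(i,j,t,p)$ and $v(i',j',t',p')$ depends only on the relative order of the entries. The pairs $ij$ and $i'j'$ are separated, crossing or nested. In each case, $H$ contains $k+1$ quadruples any two of which are in the given relative order. Hence these vertices are never adjacent.

Split $H$ into consecutive parts $H_1<H_2<H_3$. Map $V(M)$ increasingly into $H_1$, so that each edge becomes a pair $i<j$. Give the edges distinct values $t\in H_2$, with the smallest going to the edge at the first vertex and the largest to the edge at the last vertex. Give them distinct values $p\in H_3$; in case (1), the first edge gets $d$ such values. Represent each edge by $v(e,p)$ and $w_e$, where $e=(i,j,t)$.

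These vertices are in the right order. The left ends are pairwise non-adjacent, by the choice of $H$ and the stability of $Y_e(w_e)$. The first two bullets exclude all other unwanted edges. So we have a copy of $M$, thickened in case (1).

In case (2), let $L$ be the set $L(y,w_e)$ of the first edge. It is anticomplete to all right ends. If $L$ is an apex, it is anticomplete to $Z_i$, where $i$ comes from the first edge, and $Z_i$ contains the other left ends. If not, the third bullet and the absence of apexes show that each of the other $m-1$ left ends has fewer than $d$ neighbours in $L$. Either way, $d$ vertices of $L$ form the fringe.

Finally, let $e$ and $p$ correspond to the last edge, let $W=W_e$, and let $x$ be the $p$-th coordinate of $Y_e$. This edge was processed after the others. By the three bullets, its ends may be replaced by $x(z)$ and $z$ for any $z\in W$.
\end{proof}

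\begin{proposition}
If covers are available in $Z$, then $Z$ contains a copy of $F$.
\end{proposition}

\begin{proof}
Call a cover $x$ \emph{private} if $z$ is the only neighbour of $x(z)$ in its domain, for every $z$. Suppose first that private covers are available. If copies of some ordered graph are available, then so are copies of any graph obtained from it by adding a new first vertex with at most one neighbour. So every graph in which no vertex has two right neighbours is available. In $F$, at most one vertex $u$ has two right neighbours. The part of $F$ from $u$ onwards is a star with such a graph inserted between $u$ and its leaves. This part is available by Lemma~\ref{lem:prep}(i) and the mirror of (ii). We then add the earlier vertices one at a time.

Otherwise, shrink $Z$ so that it contains no private cover. Apply Lemma~\ref{lem:block} to $M_1$, using (1) if the left end of $F$ is thickened, and (2) with Lemma~\ref{lem:good} if it is fringed. Then, for $s=2,\dots,r$, apply case (2) to $M_s$, with $d=1$ and with the good cover left by the previous block. The single fringe vertex, together with the first vertex of $M_s$, supplies the last edge of $M_{s-1}$. We end with a set $S$ and a good cover $x$ with domain $W$, such that every pair $x(z),z$ completes $S$ to a copy of $F$ with its right end unmodified.

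Some $x(z)$ has a stable set of $d$ neighbours in $W$. Otherwise these degrees would be bounded, and shrinking $W$ would make $x$ private. This deals with a thickened right end.

For a fringed right end, consider the edges $yz$ of $W$ such that $y<z$ and $z$ is not adjacent to $x(y)$. Since $x$ is good, every large subset of $W$ spans such an edge. So these edges have unbounded chromatic number, and some $y$ has a stable set of $d$ right neighbours in $W$ that miss $x(y)$.
\end{proof}

\section{Large sets without covers}\label{sec:nocovers}

\subsection{Markings}

We replace $G$ by an induced subgraph on a large set that contains no cover and no mirror of a cover. A set is \emph{confined} to an interval $I$ if $I$ contains the set and all its neighbours. By our assumption, only a small set of vertices of $I$ have a neighbour outside $I$. So \emph{every large subset of $I$ can be shrunk to be confined to $I$}.

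A \emph{marking} is a map $\pi$ from a large set $W$ to $V(G)$ such that, for each $z\in W$, the vertices of $W$ between $z$ and $\pi(z)$ form a small set. One should think of $\pi(z)$ as sitting at the same place as $z$, although $\pi(W)$ may be small. A vertex \emph{avoids} $\pi$ on $Y\subseteq W$ if it is adjacent to $\pi(z)$ for only a small set of $z\in Y$.

\begin{enumerate}[(M1)]
\item For every interval $I$, only a small set of $z\in W$ have exactly one of $z$ and $\pi(z)$ in $I$. For instance, those with $\pi(z)<I$ and $z\in I$ lie between $\pi(z_0)$ and $z_0$, where $z_0$ is the last of them. In particular, the fibres of $\pi$ are small, and a vertex confined to $I$ avoids $\pi$ on $W\setminus I$.
\item If $\rho$ is a marking lying in $W$, then $\pi\circ\rho$ is a marking.
\item If finitely many vertices avoid $\pi$ on a large set $Y$, then for some $z\in Y$ the vertex $\pi(z)$ is adjacent to none of them and has a large part of $Y$ on each side.
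\end{enumerate}

Let $\xi$ be the largest size of a clique that is complete to the image of a marking. Shrink $V(G)$ so as to minimise $\xi$. Then markings together with such a clique of size $\xi$ are available, and the maximality of $\xi$ gives:
\begin{equation}\label{eq:avoid}
\text{if a clique of size $\xi$ is complete to $v$ and to $\pi(W)$, then $v$ avoids $\pi$ on $W$.}
\end{equation}

\subsection{The case $\xi=0$}

\begin{lemma}\label{lem:delay}
Every large set $Z$ contains a marking whose domain lies in an interval $I$, and whose image consists of vertices with a neighbour in $Z\setminus I$.
\end{lemma}

\begin{proof}
We build a tree of intervals of $Z$, with root $Z$. For a node $I$, let $Y(I)$ be the set of vertices of $I$ with a neighbour in $Z\setminus I$. If there is no such vertex, let $Y(I)$ consist of the first vertex of $I$. The set $Y(I)$ is small. The children of $I$ are the maximal subintervals of $I$ disjoint from $Y(I)$. Each vertex lies in exactly one set $Y(I)$, and its \emph{depth} is that of $I$. Let $Z(I)$ be the union of the sets $Y(I')$ over the children $I'$ of $I$.

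Let $u\in Y(I')$ be adjacent to a vertex $v$ of at least the same depth. If $v\in I'$, then $v$ is in $Y(I')$ or has depth one more than $u$. If $v\notin I'$, then $v$ has the same depth as $u$, and it lies in the parent of $I'$, since otherwise $u$ would have been removed earlier. So adjacent vertices whose depths have the same parity lie in a common set $Z(I)$. Hence some $Z(I)$ is large.

This node $I$ has several children, so the vertices of $Y(I)$ do have neighbours in $Z\setminus I$. Map each $z\in Z(I)$ to a vertex of $Y(I)$ that borders the child containing $z$. This is a marking.
\end{proof}

\begin{proposition}
If $\xi=0$, then $G$ contains a copy of $F$.
\end{proposition}

\begin{proof}
Here every vertex avoids every marking. After shrinking and mirroring, we may assume that the markings of Lemma~\ref{lem:delay} are available with all the outside neighbours to the left of $I$. We show by induction that every large set $Z$ contains a roomy copy of every basic graph $F'$. By (R1) and (R2), we may assume that $F'$ is as in (R3). Let $S$ be the component of its first vertex.

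Apply Lemma~\ref{lem:prep} twice, to get $Z\supseteq Z'\supseteq Z''$. In $Z''$, take a marking $\pi$ as above, with domain $W$ confined to $I$. Find a roomy copy of $F'-S$ in $W$. By (M3), there is a vertex $c=\pi(z)$ anticomplete to this copy, in the gap where the last vertex of $S$ belongs, and with large parts of that gap on both sides. Let $b\in Z''$ be a neighbour of $c$ to the left of $I$.

If $S$ has only left leaves, take neighbours of $c$ to the left of $b$, by (ii). Otherwise, take $b$ together with left neighbours of $b$ that miss $c$, by the mirror of (iii); the gap before $b$ is large by (i). All these new vertices lie to the left of $I$, so they are anticomplete to $W$.
\end{proof}

\subsection{Systems}

Assume from now on that $\xi\ge1$. An \emph{anchor} is a pair $(K,W)$, where $K=(w_1,\dots,w_\xi)$ is a clique, $W$ is large, and each $w_q$ is to the left or to the right of all of $W$. Let $\mC$ be a family of anchors that is closed under shrinking $W$. A \emph{$\mC$-marking} is a marking $\pi$ with domain $W$, together with a clique $K$ complete to $\pi(W)$ such that $(K,W)\in\mC$. It \emph{lies in} a set if $K$, $W$ and $\pi(W)$ do.

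We call $(\mC,Z)$ a \emph{system} if $\mC$-markings are available in $Z$. A \emph{subsystem} is a system $(\mC',Z')$ with $\mC'\subseteq\mC$ and $Z'\subseteq Z$. There is a system in which the side of $W$ on which $w_q$ lies depends only on $q$, and we start from it.

For a marking $\pi$ with domain $W$, let $\mC[\pi,q]$ be the family of anchors $(K,W')\in\mC$ such that $W'\subseteq W$ and $w_q$ is anticomplete to $\pi(W')$. The system $(\mC,Z)$ is \emph{$q$-extendable} if there is a $\mC$-marking $\pi$ in $Z$, with domain $W$, such that $(\mC[\pi,q],W)$ is a system. If a subsystem is $q$-extendable, so is the system. Passing to a subsystem at most once for each $q$, we reach one of two cases:
\begin{enumerate}[(I)]
\item for some $q$, every subsystem is $q$-extendable;
\item the system is not $q$-extendable for any $q$.
\end{enumerate}

\subsection{The extendable case}

\begin{proposition}
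In case (I), $G$ contains a copy of $F$.
\end{proposition}

\begin{proof}
By mirroring, assume that $w_q$ is on the left. For $s\le r$, let $C_s$ be the chain with blocks $M_s,\dots,M_r$, with its right end modified as in $F$. Its first vertex is the \emph{root}, and the neighbour of the root is the \emph{tip}. A copy of $C_s$ is \emph{tight} if its other vertices have no neighbour in $G$ at or to the left of the root. Note that in a tight copy, \emph{the root can be replaced by any earlier neighbour of the tip}, and the copy stays tight.

Let $Z_0$ be given by Lemma~\ref{lem:prep}. It suffices to find a tight copy of $C_1$ in $Z_0$. Indeed, applying (ii), or the mirror of (iii), to the edge between the root and the tip then thickens or fringes the left end.

We perform $N$ rounds, for a large integer $N$. Round $j$ starts from a large set $Z_{j-1}$ and has three steps.

\medskip\noindent\emph{Step 1.} Let $E_s(j)$ be the set of pairs (root, tip) of tight copies of $C_s$ in $Z_{j-1}$. Call $xy\in E_s(j)$ \emph{bad} if $x$ is adjacent to every $\ell$ with $y\ell\in E_s(j)$. In a monotone path $v_0v_1\dots$ of bad edges, we have $v_av_b\in E_s(j)$ for all $a<b$. Indeed, if $v_{a+1}v_b\in E_s(j)$, then $v_a$ is adjacent to $v_b$, and it can replace the root $v_{a+1}$. So such a path is a clique, and the bad edges form a $k$-colourable graph.

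Choose a large set $Z'_{j-1}\subseteq Z_{j-1}$ that spans no bad edge, for any $s$, and that satisfies Lemma~\ref{lem:prep}(iii) with $2d$ in place of $d$.

\medskip\noindent\emph{Step 2.} Apply $q$-extendability to the current system on $Z'_{j-1}$. It gives a marking $\pi_j$ with domain $W_j$ and a vertex $x_j=w_q$, and we pass to the new system obtained from $\pi_j$. These objects lie in $Z'_{j-1}$. The vertex $x_j$ is to the left of $W_j$, it is complete to $\pi_j(W_j)$, and it is anticomplete to $\pi_i(W_j)$ for all $i<j$.

Shrink $W_j$ so that $x_j<\pi_j(W_j)$ and so that, for each $s$, either all or none of the pairs $x_j\pi_j(z)$ are in $E_s(j)$. If all are, we say that round $j$ is \emph{$s$-successful}.

\medskip\noindent\emph{Step 3.} Choose $u_j,v_j\in W_j$ and an interval $I_j$ such that $W_j\cap I_j$ is large and
\[
x_j<\pi_i(u_j)<I_j<\pi_i(v_j)\qquad\text{for all } i\le j .
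\]
By Step 1 of round $i$, we can attach the following \emph{pieces}, lying in $Z_{i-1}$, to each vertex $\pi_i(v_j)$:
\begin{itemize}
\item a stable set of $2d$ right neighbours that miss $x_i$;
\item for each $s$ such that round $i$ is $s$-successful, a tight copy of $C_s$ with root $\pi_i(v_j)$ whose tip misses $x_i$.
\end{itemize}
Let $Z_j\subseteq W_j$ be large and confined to $I_j$, with $\pi_i(Z_j)\subseteq I_j$ for all $i\le j$. Shrink it so that each of the vertices $\pi_i(u_j)$ and $\pi_i(v_j)$, and each vertex of these pieces, is complete or anticomplete to each set $\pi_{i'}(Z_j)$ with $i'\le j$.

\medskip
The following claim, for $s=1$, completes the proof.

\begin{claim}
For each $s\le r$ there is $N_s$, depending only on $F$ and $k$, such that among any $N_s$ rounds one is $s$-successful.
\end{claim}

\begin{proofclaim}
We use downward induction on $s$. If $s<r$, we discard fewer than $N_{s+1}$ of the given rounds so that all remaining ones are $(s+1)$-successful, and we let $\Lambda(i,h)$ consist of the tip of the copy of $C_{s+1}$ attached to $\pi_i(v_h)$. If $s=r$, we let $\Lambda(i,h)$ be the stable set of $2d$ vertices attached to $\pi_i(v_h)$, in a fixed order.

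By Ramsey's Theorem, there is a set $H$ of remaining rounds, as large as we wish, with the following property. For $i,i'<h$ in $H$, whether $\pi_i(u_h)$, or $\pi_i(v_h)$, or a given vertex of $\Lambda(i,h)$, is complete to $\pi_{i'}(Z_h)$ depends only on whether $i'<i$, $i'=i$ or $i'>i$.

For $\pi_i(u_h)$, the answer is always negative. Otherwise take a decreasing, constant or increasing sequence $i_0,\dots,i_k$ in $H$, as appropriate, and larger indices $h_0<\dots<h_k$ in $H$. Since $u_{h_b}\in Z_{h_a}$ for $a<b$, the vertices $\pi_{i_a}(u_{h_a})$ would form a clique. The same argument applies to $\pi_i(v_h)$. If $s=r$, we keep $d$ vertices of each $\Lambda(i,h)$, in the same positions, that behave alike for $i'<i$. So for $i'<i<h$ in $H$, the set $\Lambda(i,h)$ is either always complete or always anticomplete to $\pi_{i'}(Z_h)$.

Map $V(M_s)$ increasingly into $H$. Represent an edge whose ends go to $i<h$ by $x_i$ and $\pi_i(u_h)$; we say that these vertices have \emph{indices} $i$ and $h$. Vertices appear in the order of their indices, and a vertex of index $h$ lies to the left of $I_h$. They form a copy of $M_s$, for the following reasons.
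\begin{itemize}
\item A vertex of index $h$ has no neighbour in $Z_h$, which contains $x_j$ and the image of $\pi_j$ for all $j>h$.
\item If $i<j<h$, then $x_j$ misses $\pi_i(u_h)$, by Step 2.
\item If $i,i'<h<h'$, then $\pi_i(u_h)$ misses $\pi_{i'}(u_{h'})$, by the choice of $H$.
\end{itemize}
If $s=r$ and the right end is thickened, use $d$ indices for the last vertex. This gives a copy of $C_r$. In all other cases we must attach a piece to the last vertex, and we distinguish the two behaviours of $\Lambda$.

\emph{Suppose that $\Lambda(i,h)$ is complete to $\pi_{i'}(Z_h)$.} Choose the indices so that the last vertex has index $h'$, and so that there are $i<h<h'$ in $H$ above all other indices. The last vertex is then some $y=\pi_{i'}(u_{h'})$ with $i'<i$. It is complete to $\Lambda(i,h)$ and lies to the left of $\pi_i(v_h)$. So it can replace $\pi_i(v_h)$ as the root of the piece. The other vertices of $M_s$ lie to the left of $I_{i-1}$, so they are anticomplete to the piece, which lies in $Z_{i-1}$.

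\emph{Suppose that $\Lambda(i,h)$ is anticomplete to $\pi_{i'}(Z_h)$.} Let $x_i$ be the left end of the last edge. Choose the indices so that some $h\in H$ lies strictly between $i$ and the next index used. Replace the last vertex by $y=\pi_i(v_h)$, and add its piece. The set $\{y\}\cup\Lambda(i,h)$ lies in $Z_{i-1}$ and to the right of $I_h$. It therefore misses the vertices of index less than $i$, and the vertices of $Z_h$. By the choice of $H$, it misses the vertices $\pi_{i'}(u_{h'})$ with $i'<i$ and $h'>h$. The only remaining vertex of $M_s$ is $x_i$, which is adjacent to $y$ and misses $\Lambda(i,h)$. The rest of the piece has no neighbour to the left of $y$, by tightness.

In every case we have a copy of $C_s$. Let $x_j$ be its root. Its tip is in $\pi_j(W_j)$. Since the first and last vertices of $M_s$ are non-adjacent, all its other vertices lie in $Z_j$, which is confined to $I_j>x_j$. So the copy is tight and lies in $Z_{j-1}$, and round $j$ is $s$-successful.
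\end{proofclaim}
\end{proof}

\subsection{The non-extendable case}

We now assume (II) for the system $(\mC,Z)$, and we work inside $Z$. By mirroring, assume that $w_1$ is on the right.

Call a $\mC$-marking $\pi$ with domain $W$ \emph{settled} if, for every $\mC$-marking $\sigma$ lying in $W$, the clique of $\sigma$ is complete to $\pi(z)$ for all but a small set of $z$ in the domain of $\sigma$. \emph{Every $\mC$-marking can be settled by shrinking its domain.} Indeed, by (II), for each $q$ in turn we can shrink the domain so that it contains no $\mC[\pi,q]$-marking. We also note:

\begin{enumerate}[(A)]
\item If $\pi$ is settled, then every large subset $Y$ of its domain contains a stable set $R$ of $d$ vertices and a large set $Y'<R$, such that $R$ is complete to $\pi(Y')$ and anticomplete to $Y'$.
\end{enumerate}
To see this, take a $\mC$-marking in $Y$ and put its vertex $w_1$ in $R$. Pass to the vertices $z$ of its domain such that $w_1$ is adjacent to $\pi(z)$ but not to $z$, and repeat.

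Call a $\mC$-marking $\pi$ \emph{fertile} if every large subset $Y$ of its domain contains a $\mC$-marking $\sigma$ with the following property: the domain of $\sigma$ is confined to an interval $I$, and every vertex in the image of $\sigma$ has a stable set of $d$ neighbours in $\pi(Y)$ to the left of $I$.

\begin{lemma}\label{lem:fertile}
For every $\mC$-marking $\pi$ with domain $W$, there is a fertile and settled $\mC$-marking whose domain lies in $W$ and whose image lies in $\pi(W)$.
\end{lemma}

\begin{proof}
Choose $\mC$-markings $\pi^1,\dots,\pi^a$ with a common domain $W'\subseteq W$, such that $\pi^1(W')\subseteq\pi(W)$ and each $Q(z)=\{\pi^1(z),\dots,\pi^a(z)\}$ is a clique of size $a$. Do so with $a$ maximum, and shrink $W'$ so that they are all settled. We show that $\pi^1$ is fertile.

Let $Y\subseteq W'$ be large. Let $Y_1$ be the set of $y\in Y$ for which there is $f(y)\in Y$ such that $f(y)<y$, the vertex $y$ is complete to $Q(f(y))$, and $y$ has a stable set of $d$ neighbours in $\pi^1(Y)$ to the left of $f(y)$. Consider any $\mC$-marking in $Y$. Its vertex $w_1$ is complete to $Q(z)$ for a large set of $z<w_1$. Taking the last such $z$ as $f(w_1)$ and using (M1), we see that $w_1\in Y_1$. So $Y\setminus Y_1$ contains no $\mC$-marking, and $Y_1$ is large. Take a $\mC$-marking $\sigma$ in $Y_1$, with domain $U$, and set $g=f\circ\sigma$.

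Scan $V(G)$ from left to right and cut it into intervals. End the current interval as soon as it contains both $z$ and $g(z)$ for some $z\in U$, and call this $z$ its \emph{witness}. Suppose that every interval meets $U$ in a small set. For $z\in U$, let $\rho(z)$ be the witness of the interval of $z$, or of the previous interval if there is none. Then $\rho$ and $g\circ\rho$ are markings with domain $U$. By (M2), the maps $\pi^p\circ g\circ\rho$ for $p\le a$, and $\sigma\circ\rho$, are $\mC$-markings with the same cliques as $\pi^p$ and $\sigma$. Their values at each point are pairwise adjacent. This contradicts the maximality of $a$.

So some interval meets $U$ in a large set. Removing its last vertex gives an interval $I$ such that $g(z)\notin I$ for all $z\in U\cap I$. Shrink $U\cap I$ so that it is confined to $I$ and $\sigma$ maps it into $I$. Since $g(z)<\sigma(z)$, we then have $g(z)<I$. Thus $\sigma$ is as required.
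\end{proof}

\begin{proposition}
In case (II), $G$ contains a copy of $F$.
\end{proposition}

\begin{proof}
If the right end of $F$ is fringed, let $F^-=F$. If it is thickened, let $F^-$ be $F$ without the star that contains its last vertex. Call a gap \emph{relevant} if it is open and does not lie to the right of the centre of the right fringe.

\begin{claim}
Let $F'$ be a union of components of $F^-$, and let $\Pi$ be a finite set of settled $\mC$-markings with domain $W$. Then $W$ contains a copy of $F'$, and each relevant gap of this copy contains a large subset of $W$ on which every vertex of the copy avoids every member of $\Pi$.
\end{claim}

\begin{proofclaim}
We use induction on $|V(F')|$, the empty case being trivial. We call the large subsets in the statement \emph{gap sets}.

Suppose that $F'$ has a closed interval $J$ other than $\emptyset$ and $V(F')$. If $J$ contains the right fringe, replace $J$ by its complement. Then $J$ lies in a relevant gap of $F'-J$. Embed $F'-J$. Shrink the corresponding gap set so that it is anticomplete to the copy and confined to an interval inside the gap, and embed $F'[J]$ in it. By (M1), the new vertices avoid $\Pi$ on the other gap sets.

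So we may assume that $F'$ is indecomposable. Let $S$ be the component of its first vertex. Either $S$ has one of the two forms described in (R3), or $F'=S$ is the star of the right fringe. Set aside a large initial part of $W$ as the first gap set. From now on we work in a large part of $W$ confined to an interval to its right, so that all vertices we choose avoid $\Pi$ on this first gap set.

Whenever we take a new $\mC$-marking, we shrink its domain so that its clique is complete to $\pi(z)$, for all $\pi\in\Pi$ and all $z$ in the domain. By~\eqref{eq:avoid}, \emph{the vertices in its image then avoid $\Pi$ on its domain}. This property survives shrinking the domain and applying Lemma~\ref{lem:fertile}.

Take a $\mC$-marking, and turn it into a fertile one $\pi_1$ by Lemma~\ref{lem:fertile}. Fertility gives a $\mC$-marking $\pi_2$ whose domain is confined to an interval $I$. Every vertex in its image has a stable set of $d$ neighbours in the image of $\pi_1$, to the left of $I$. The centre of $S$ will be taken in the image of $\pi_2$, and its left leaves among these neighbours. The left leaves are thus anticomplete to the domain of $\pi_2$.

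\emph{Suppose that $S$ has only left leaves.} Settle $\pi_2$. Apply induction to $F'-S$ in its domain, with $\Pi\cup\{\pi_2\}$. Choose the centre $\pi_2(z)$ by (M3) in the appropriate gap set, which it splits into two gap sets.

\emph{Suppose that the centre of $S$ is two-sided.} Make $\pi_2$ fertile and settled by Lemma~\ref{lem:fertile}. Set aside a large initial part $W^\circ$ of its domain, as the gap set between the left leaves and the centre. Let $Y$ be a large part of the domain confined to an interval $I'>W^\circ$, with $\pi_2(Y)\subseteq I'$. All vertices of $Y$ avoid $\Pi$ on $W^\circ$, and they miss the left leaves.

If $F'=S$ is the star of the right fringe, apply (A) to $\pi_2$ and $Y$. Take the centre in $\pi_2(Y')$, to the left of $R$, and take $R$ as the right leaves.

Otherwise $S$ has one right leaf. By fertility, take a $\mC$-marking $\pi_3$ in $Y$, with domain confined to an interval $I''$, such that every vertex in its image has a neighbour in $\pi_2(Y)$ to the left of $I''$. Settle $\pi_3$, and apply induction to $F'-S$ in its domain, with $\Pi\cup\{\pi_3\}$. Choose the right leaf $\pi_3(z)$ by (M3) in the appropriate gap set. Its neighbour to the left of $I''$ is the centre, and this vertex is anticomplete to the domain of $\pi_3$.

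In each case we have a copy of $F'$. Its vertices avoid $\Pi$ on all gap sets, by the property in italics or by confinement.
\end{proofclaim}

If the right end of $F$ is fringed, apply the claim to $F$ with $\Pi=\emptyset$. If it is thickened, take a settled $\mC$-marking $\pi$, and take $R$ and $Y'$ from (A). Apply the claim to $F^-$ in $Y'$, with $\Pi=\{\pi\}$. By (M3), some vertex of $\pi(Y')$ lies in the gap of the missing centre and is anticomplete to the copy. Together with $R$, it completes a copy of $F$.
\end{proof}

This completes the proof of Proposition~\ref{prop:chain}, and with it the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:tour}.

\section{Conclusion and future directions}

Theorem~\ref{thm:main} gives a polynomial-time test for being $\chi$-binding. Check that left and right neighbourhoods are intervals, split along closed intervals, and check that the indecomposable parts are basic.

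The theorem does not characterise $\dic$-binding tournaments. Forbidding a tournament forbids all its backedge graphs at once, and a finite set of ordered graphs can bind the chromatic number although none of its members does. The set of all orderings of the four-vertex path is an example.

\begin{question}
Which $\dic$-binding tournaments, if any, have no backedge graph in $\mF$?
\end{question}

Our proof makes no attempt to control the binding function.

\begin{question}
For which $F\in\mF$ can the binding function be taken to be a polynomial?
\end{question}

\begin{thebibliography}{99}
\bibitem{AACL} P.~Aboulker, G.~Aubian, P.~Charbit and R.~Lopes. Clique number of tournaments. arXiv:2310.04265.
\bibitem{Aub} G.~Aubian. Computing the clique number of tournaments. arXiv:2401.07776.
\bibitem{AC} G.~Aubian and S.~Coulomb. Clique number of tournaments II. arXiv:2609.07481.
\bibitem{ARU} M.~Axenovich, J.~Rollin and T.~Ueckerdt. Chromatic number of ordered graphs with forbidden ordered subgraphs. \emph{Combinatorica} 38, 2018.
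\bibitem{BCTT} R.~Bourneuf, J.~Cocquet, C.~Tang and S.~Thomass\'e. A polynomial-time approximation algorithm for complete interval minors. 2025.
\bibitem{BT} R.~Bourneuf and S.~Thomass\'e. Bounded twin-width graphs are polynomially $\chi$-bounded. arXiv:2303.11231.
\bibitem{BDW} M.~Bria\'nski, J.~Davies and B.~Walczak. Coloring ordered graphs with excluded induced ordered matchings. Talk by B.~Walczak, BIRS workshop 22w5009, August 2022.
\bibitem{Bur} J.~P.~Burling. \emph{On coloring problems of families of polytopes}. PhD thesis, University of Colorado, 1965.
\bibitem{CSS17} M.~Chudnovsky, A.~Scott and P.~Seymour. Induced subgraphs of graphs with large chromatic number. III. Long holes. \emph{Combinatorica} 37, 2017.
\bibitem{CSS19} M.~Chudnovsky, A.~Scott and P.~Seymour. Induced subgraphs of graphs with large chromatic number. XI. Orientations. \emph{European J. Combin.} 76, 2019.
\bibitem{Erd} P.~Erd\H{o}s. Graph theory and probability. \emph{Canad. J. Math.} 11, 1959.
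\bibitem{GL} A.~Gy\'arf\'as and J.~Lehel. On-line and first fit colorings of graphs. \emph{J. Graph Theory} 12, 1988.
\bibitem{KT} H.~A.~Kierstead and W.~T.~Trotter. Colorful induced subgraphs. \emph{Discrete Math.} 101, 1992.
\bibitem{KW} T.~Krawczyk and B.~Walczak. On-line approach to off-line coloring problems on graphs with geometric representations. \emph{Combinatorica} 37, 2017.
\bibitem{Mat} J.~Matou\v{s}ek. \emph{Using the Borsuk--Ulam Theorem}. Springer, 2003.
\bibitem{NSS} T.~Nguyen, A.~Scott and P.~Seymour. Some results and problems on tournament structure. arXiv:2306.02364.
\bibitem{PT} P.~Pournajafi and N.~Trotignon. Burling graphs revisited, part I: New characterizations. \emph{European J. Combin.} 110, 2023.
\bibitem{RW} A.~Rok and B.~Walczak. Outerstring graphs are $\chi$-bounded. \emph{SIAM J. Discrete Math.} 33, 2019.
\bibitem{TZ} C.~Tang and J.~Zhang. Bounded twin-width tournaments are $\dic$-bounded. arXiv:2609.02763.
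\bibitem{Tom} I.~Tomon. Geometric triangle-free graphs of large chromatic number. arXiv:2610.03517.
\end{thebibliography}

\end{document}
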